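# Prime divisors and composite terms of generic linear recurrences, without the Riemann hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(u_n)$ be a nonzero integer linear recurrence sequence whose characteristic polynomial has degree $d$ and Galois group $S_d$. We prove unconditionally that, for $d\ge16$, the primes dividing some term have positive lower density, and that this lower density is $1-O((\log d)^2/d)$. The same holds for the primes modulo which the sequence takes every value. The best previous bound for prime divisors was $1/(d-1)$, under the generalized Riemann hypothesis. For all sufficiently large $d$ we also prove that almost all terms are composite.

## 1. Introduction

Let $P\in\mathbb Z[X]$ be monic of degree $d$. Let $u=(u_n)_{n\ge0}$ be an integer sequence, not identically zero, that satisfies the linear recurrence with characteristic polynomial $P$. We call $u$ *generic of order $d$* if $P$ has Galois group $S_d$. Almost all polynomials have this group. An example is $X^d-X-1$ [Os], which gives $u_{n+d}=u_{n+1}+u_n$.

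We consider two questions.

**(A)** Does a positive proportion of the primes divide some term of $u$?

**(B)** Is $|u_n|$ composite for almost all $n$?

### Previous results

Pólya [Po] proved that a nondegenerate recurrence of order at least 2 has infinitely many prime divisors. Moree and Stevenhagen [MS], following Stephens [St], answered (A) under the generalized Riemann hypothesis (GRH) for second order recurrences with rational roots.

For generic sequences of order $d\ge3$, Roskam [Ro] answered (A) assuming a generalization of Artin's primitive root conjecture. The best result is due to Järviniemi [Jä]: under GRH, the prime divisors of a nondegenerate generic sequence have lower density at least $1/(d-1)$. He notes that heuristics suggest the bound $1-1/d!$. He also notes that his method handles only the primes at which $P$ has factorization type $(1,d-1)$, and gives neither equidistribution nor a nontrivial lower bound for the number of residues attained.

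Unconditionally, positive density was known only for special sequences, such as those with a zero term or those in [Ba]. In general, Shparlinski [Sh] showed that the nonzero terms among the first $N$ have $\gg N/\log N$ distinct prime divisors. This gives $\gg\log x/\log\log x$ prime divisors up to $x$. For $d=2$, Murty, Séguin and Stewart [MSS] improved this to $\gg\log x$. The recent preprint [OA] on Artin's conjecture gives $\gg x/(\log x)^2$ primes with a prescribed integer primitive root, which is less than a positive proportion.

Question (B) goes back to Hooley [Ho] for sequences such as $2^n+5$. Järviniemi and Teräväinen [JT] answered it for $a^n-b$, assuming GRH and a Brun–Titchmarsh hypothesis for Kummer fields. I know of no previous answer for generic sequences of any order $d\ge3$, even under GRH.

### New results

All three theorems are unconditional and hold for all nonzero choices of initial values.

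**Theorem 1.** *Let $u$ be generic of order $d\ge16$. The set of primes $p$ such that $u$ takes every value modulo $p$ has positive lower density. This lower density is at least*
$$1-C\,\frac{(\log d)^2}{d},$$
*where $C$ is an absolute constant. In particular, both statements hold for the set of prime divisors of $u$.*

**Theorem 2.** *There is an absolute constant $d_0$ with the following property. If $u$ is generic of order $d\ge d_0$, then for a set of primes $p$ of positive density, and for every $v\in\mathbb Z$,*
$$\left|\lim_{x\to\infty}\frac{\#\{n\le x:u_n\equiv v \pmod p\}}{x}-\frac1p\right|\le p^{-1-1/40}.$$

Let $\omega(m)$ be the number of distinct primes dividing $m$, with $\omega(0)=\infty$.

**Theorem 3.** *Let $u$ be generic of order $d\ge d_0$. There is $c=c(d)>0$ such that*
$$\sum_{n\le x}2^{-\omega(u_n)}\ll_u\frac{x}{(\log x)^{c}}.$$
*In particular, $|u_n|$ is prime for only $O(x/(\log x)^c)$ indices $n\le x$. For almost all $n$, it is composite and has at least $c\log\log n$ distinct prime factors.*

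This settles (A) for generic sequences of order at least 16, and (B) for generic sequences of all large orders. We do not treat the orders $3\le d\le15$, prove that the density of prime divisors exists, or compute $d_0$.

### Method

In [MS], divisibility by $p$ becomes the condition $b\in\langle a\rangle$ in $\mathbb F_p^*$. This condition is decided one prime $\ell$ at a time, by comparing the $\ell$-parts of the indices of $a$ and $b$. GRH is needed there to make the comparison come out the right way at all $\ell$ simultaneously.

A similar comparison appears below, in a setting where either outcome is good enough. Suppose that $P$ has three suitable irreducible factors modulo $p$. Then, after scaling, $u_n$ takes the form
$$y_1+a^my_2+b^my_3+w(m),$$
where $m,y_1,y_2,y_3$ vary independently. In each Sylow subgroup of $\mathbb F_p^*$, one of $b\in\langle a\rangle$ and $a\in\langle b\rangle$ holds, and both lead to the same mixing inequality (Lemma 7). Hence only the size of $\langle a,b\rangle$ matters, and an unconditional lower bound for it suffices.

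Several ingredients come from earlier work. The variable $m$ comes from the norm substitution in [Jä]. Splitting an exponential sum along nearly coprime periods appears, for example, in [BBG]. Lemma 5 is the argument of Matthews [Ma] and Gupta–Murty [GM]. Averaging over dilates is familiar from sum-product theory [BKT]. The product of block weights in Section 6 follows the Brun–Hooley sieve [FH].

Besides standard results such as the Chebotarev and Brun–Titchmarsh theorems, we use the following two theorems. The second is not needed for Theorem 1.

**Theorem ESS** (Evertse–Schlickewei–Schmidt [ESS]). *Let $\Gamma\subset\mathbb C^*$ be a finitely generated group and let $c_1,\dots,c_s\in\mathbb C^*$. The number of solutions $z_1,\dots,z_s\in\Gamma$ of $c_1z_1+\dots+c_sz_s=1$ with no vanishing subsum is bounded in terms of $s$ and the rank of $\Gamma$ alone.*

**Theorem BC** (Bourgain–Chang [BC]). *For each $\varepsilon>0$ there is $\delta(\varepsilon)>0$ with the following property. Let $q=p^k$ and $n\mid q-1$. Suppose that*
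$$\gcd\Big(n,\frac{q-1}{p^\nu-1}\Big)<q^{1-\varepsilon}p^{-\nu}$$
*for all $\nu\mid k$ with $1\le\nu<k$. Then $\sum_{z\in\mathbb F_q}\psi(z^n)\ll_\varepsilon q^{1-\delta(\varepsilon)}$ for every nontrivial additive character $\psi$ of $\mathbb F_q$.*

We write $\mathbf e(\theta)=\exp(2\pi i\theta)$. Unless stated otherwise, implied constants may depend on $u$ and $\varepsilon$.

## 2. Separating the variables

Let $u$ be generic of order $d\ge5$. Let $\alpha_1,\dots,\alpha_d$ be the roots of $P$, let $K$ be its splitting field, and identify $\operatorname{Gal}(K/\mathbb Q)$ with $S_d$. There are unique $\gamma_i\in K$ with
$$u_n=\sum_{i=1}^d\gamma_i\alpha_i^n.$$
Uniqueness gives $\tau(\gamma_i)=\gamma_{\tau(i)}$ for $\tau\in S_d$. Hence all the $\gamma_i$ are nonzero.

**Lemma 4.** *If $f_1,\dots,f_d$ are integers with sum $0$, and $\prod\alpha_i^{f_i}$ is a root of unity, then all $f_i$ are $0$.*

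*Proof.* Suppose $f_i\ne f_j$. Apply the transposition $(i\,j)$ and divide. This shows that $\alpha_i/\alpha_j$ is a root of unity. By conjugation, so is every quotient of two roots. Hence $\alpha_1^N=\dots=\alpha_d^N\in\mathbb Q$ for some $N\ge1$. Then $\operatorname{Gal}(K/\mathbb Q)$ is solvable, a contradiction. So the $f_i$ are all equal, and therefore zero. ∎

Fix $\sigma\in S_d$. For $y\in K^*$ and $f=\sum f_sX^s\in\mathbb Z[X]$, put $y^{[f]}=\prod_s\sigma^s(y)^{f_s}$. Suppose that $i$ lies in a cycle of $\sigma$ of length $k$. Then $\alpha_i^{[f]}=1$ whenever $X^k-1$ divides $f$. Conversely, Lemma 4 gives
$$f(1)=0\ \text{ and }\ \alpha_i^{[f]}=1\quad\Longrightarrow\quad X^k-1\mid f.\tag{1}$$

Let $\mathcal P_\sigma$ be the set of unramified primes $p$ that lie below a prime $\mathfrak p$ of $K$ with Frobenius element $\sigma$. We omit the finitely many $p$ above which some $\alpha_i$ or $\gamma_i$ is not a unit. By Chebotarev's theorem, the density of $\mathcal P_\sigma$ is the proportion of permutations conjugate to $\sigma$.

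For each $p\in\mathcal P_\sigma$, fix such a $\mathfrak p$ and denote reduction modulo $\mathfrak p$ by a bar. For every $\mathfrak p$-unit $y$,
$$\overline{y^{[f]}}=\bar y^{\,f(p)}.\tag{2}$$
The sequence $\bar u_n$ is purely periodic, and we extend it to all $n\in\mathbb Z$.

We will use the following counting principle.

**(∗)** *Let $z\ne0$ be a sum of $O(1)$ terms, each of which is, up to sign, a product of $O(N)$ factors from $\{\gamma_i,\alpha_i^{\pm1}\}$. Then $\bar z=0$ for only $O(N)$ primes $p\in\mathcal P_\sigma$.*

Indeed, multiplying $z$ by a positive integer of size $\exp(O(N))$ gives an algebraic integer. Its norm is nonzero, has size $\exp(O(N))$, and is divisible by every such $p$.

Fixed points of $\sigma$ count as cycles. Call an integer $e\ge2$ *private* to a cycle $C$ if $e$ divides $|C|$ and does not divide the length of any other cycle. With $\Phi_e$ the cyclotomic polynomial, put
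$$\Psi_C=\prod_{e\text{ private to }C}\Phi_e,\qquad r(C)=\deg\Psi_C.$$
If $r(C)>0$, then $|C|$ itself is private to $C$.

Suppose that $\sigma$ has three distinct cycles $C_1,C_2,C_3$ with $r_j=r(C_j)>0$. Let $M$ be the least common multiple of the polynomials $X^{|C|}-1$, over all cycles $C$ of $\sigma$. It is a product of distinct cyclotomic polynomials. Put
$$Q_0=\frac{M}{X-1},\qquad Q_j=\frac{M}{\Psi_{C_j}}\quad(j=1,2,3).$$
For $j\ge1$, the polynomial $Q_j$ vanishes at $1$ and is coprime to $\Psi_{C_j}$. It is divisible by $X^{|C|}-1$ for every cycle $C\ne C_j$, so $\alpha_i^{[Q_j]}=1$ for $i\notin C_j$.

For $i\in C_j$ and $g\in\mathbb Z[X]$, define
$$a_j=\alpha_i^{[Q_0]}=\Big(\prod_{h\in C_j}\alpha_h\Big)^{Q_0(1)/|C_j|},\qquad \beta_i=\alpha_i^{[Q_j]},\qquad Y_j(g)=\sum_{i\in C_j}\gamma_i\beta_i^{[g]}.$$
Both $a_j$ and $Y_j(g)$ are fixed by $\sigma$, so their reductions lie in $\mathbb F_p$.

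Let $m\in\mathbb Z$ and $g_1,g_2,g_3\in\mathbb Z[X]$, and put $n=mQ_0(p)+\sum_{j=1}^3Q_j(p)g_j(p)$. Then (2) gives the basic identity
$$\bar u_n=\sum_{j=1}^3\bar a_j^{\,m}\,\overline{Y_j(g_j)}+w(m).\tag{3}$$
Here $w(m)\in\mathbb F_p$ is the contribution of the remaining cycles. It does not depend on the $g_j$.

## 3. The basic estimates

Let $G_p=\langle\bar a_2/\bar a_1,\ \bar a_3/\bar a_1\rangle\subset\mathbb F_p^*$, and let $\varepsilon>0$ be small.

**Lemma 5.** *We have $|G_p|\ge x^{2/3-\varepsilon}$ for all but $O(x^{1-\varepsilon})$ primes $p\in\mathcal P_\sigma\cap(x,2x]$.*

*Proof.* Since $Q_0(1)\ne0$, Lemma 4 shows that $a=a_2/a_1$ and $b=a_3/a_1$ are multiplicatively independent. Let $N=\lceil x^{1/3-\varepsilon/2}\rceil$. If $|G_p|<N^2$, then by the pigeonhole principle $\mathfrak p$ divides $a^sb^t-1$ for some $(s,t)\ne(0,0)$ with $|s|,|t|<N$. By (∗), this happens for $O(N^3)$ primes. ∎

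Let $B_j(N)$ be the set of $g\in\mathbb Z[X]$ of degree less than $r_j$ with all coefficients in $[-N,N]$.

**Lemma 6.** *Fix $j$, and write $Y=Y_j$, $r=r_j$, $B=B_j$. Let $N\ge1$.*

1. *There are $O(N^{r-1})$ elements $g\in B(N)$ with $Y(g)=0$. If $|C_j|$ is prime, there are $O(1)$.*
2. *For all but $O(x^{1-\varepsilon})$ primes $p\in\mathcal P_\sigma\cap(x,2x]$,*
$$\#\{(g,g')\in B(N)^2:\ Y(g)\ne0,\ \overline{Y(g)}=\overline{Y(g')}\}\ll N^r+N^{2r+1}x^{\varepsilon-1}.$$
*If $|C_j|$ is prime, the condition $Y(g)\ne0$ may be omitted.*

*Proof.* Write $C=C_j$ and $k=|C|$. All polynomials $g$ below have degree less than $r$.

Consider an equation $\sum_ic_iz_i=y$ with at most $d$ terms, with $c_i,y\ne0$, and with unknowns $z_i\in\langle\alpha_1,\dots,\alpha_d\rangle$. In any solution, a minimal subsum equal to $y$ has no vanishing subsum. By Theorem ESS, there is therefore a set of $O(1)$ numbers that contains at least one coordinate $z_i$ of every solution. The bound on its size is uniform in $y$.

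(1) Fix $h\in C$. If $Y(g)=0$, then
$$\sum_{i\in C\setminus\{h\}}\gamma_i(\beta_i/\beta_h)^{[g]}=-\gamma_h.$$
So for some $i\ne h$, the number $(\beta_i/\beta_h)^{[g]}$ lies in a fixed finite set. Write $i=\sigma^s(h)$ with $0<s<k$. If $g$ and $g'$ give the same value of this number, then (1) yields
$$X^k-1\mid(X^s-1)\,Q_j\cdot(g-g').$$
Since $\Phi_k$ divides neither $X^s-1$ nor $Q_j$, it divides $g-g'$.

In particular, $g-g'$ is not a nonzero constant. So each value arises from $O(N^{r-1})$ elements of $B(N)$. If $k$ is prime, then $r=\deg\Phi_k$ and hence $g=g'$.

(2) For $i\in C$, the map $g\mapsto\beta_i^{[g]}$ is injective: by (1), equal values force $\Psi_C\mid g-g'$. Hence $Y$ takes each nonzero value $O(1)$ times, uniformly in the value. So there are $O(N^r)$ pairs with $Y(g)=Y(g')\ne0$.

By (∗), a pair with $Y(g)\ne Y(g')$ satisfies $\overline{Y(g)}=\overline{Y(g')}$ for $O(N)$ primes. Summed over all pairs and all primes, there are $O(N^{2r+1})$ such coincidences. Thus only $O(x^{1-\varepsilon})$ primes have more than $N^{2r+1}x^{\varepsilon-1}$ of them.

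The last assertion follows from part (1). ∎

The next lemma uses the prime-by-prime comparison of two cyclic subgroups.

**Lemma 7.** *Let $A$ be a finite cyclic group, let $b_1,b_2,b_3\in A$, and let $G=\langle b_2/b_1,b_3/b_1\rangle$. Let $m$ be uniformly distributed modulo $|A|$. For all functions $f_j:A\to[0,\infty)$,*
$$\mathbb E_m\sum_{t\in A}\prod_{j=1}^3f_j(b_j^mt)\le|G|^{-1/2}\prod_{j=1}^3\|f_j\|,\qquad\text{where }\|f\|^2=\sum_{t\in A}f(t)^2.$$

*Proof.* Replacing $t$ by $b_1^{-m}t$, we may assume $b_1=1$.

Suppose first that $|A|$ is a prime power. Then $b_2\in\langle b_3\rangle$ or $b_3\in\langle b_2\rangle$. By symmetry we may assume $G=\langle b_3\rangle$. By Cauchy–Schwarz, the square of the left side is at most
$$\Big(\mathbb E_m\sum_tf_2(b_2^mt)^2\Big)\Big(\sum_tf_1(t)^2\,\mathbb E_mf_3(b_3^mt)^2\Big)\le\|f_2\|^2\,\|f_1\|^2\,\frac{\|f_3\|^2}{|G|}.$$

In general, use induction on the number of primes dividing $|A|$. Write $A=A'\times A''$ with nontrivial factors of coprime orders. Then $G=G'\times G''$, and the residues $m'$ and $m''$ of $m$ modulo $|A'|$ and $|A''|$ are independent.

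For fixed $m'$ and $t'\in A'$, apply the inequality in $A''$. Then apply the inequality in $A'$ to the functions $t'\mapsto\|f_j(t',\cdot)\|$. The resulting constant is $|G''|^{-1/2}|G'|^{-1/2}=|G|^{-1/2}$. ∎

For a random variable $y$ with values in $\mathbb F_p$, put
$$L(y)=p\sum_{v\in\mathbb F_p}\mathbb P(y=v)^2=\sum_{t\in\mathbb F_p}|\mathbb E\,\mathbf e(ty/p)|^2.$$

**Lemma 8.** *Let $p\in\mathcal P_\sigma$. Let $m,\xi_1,\xi_2,\xi_3$ be independent random variables, with $m$ uniform modulo a multiple of $p-1$. For $j=1,2,3$, let $y_j\in\mathbb F_p$ and $\chi_j\in\mathbb C$ be functions of $\xi_j$. Let $w\in\mathbb F_p$ and $\chi_0\in\mathbb C$ be functions of $m$. Assume $|\chi_j|=1$ for $0\le j\le3$, and put $U=\sum_j\bar a_j^{\,m}y_j+w$. Then for every $v\in\mathbb F_p$,*
$$\Big|\mathbb E\Big[\Big(1_{U=v}-\frac1p\Big)\chi_0\chi_1\chi_2\chi_3\Big]\Big|\le\frac1p\left(\frac{L(y_1)L(y_2)L(y_3)}{|G_p|}\right)^{1/2}.$$

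*Proof.* Put $f_j(t)=|\mathbb E[\chi_j\,\mathbf e(ty_j/p)]|$. Expanding the square and summing over $t$ gives $\sum_tf_j(t)^2\le L(y_j)$. We have
$$1_{U=v}-\frac1p=\frac1p\sum_{t\ne0}\mathbf e\big(t(U-v)/p\big).$$
By independence, the left side in the lemma is therefore at most $p^{-1}\,\mathbb E_m\sum_{t\ne0}\prod_jf_j(\bar a_j^{\,m}t)$. Now apply Lemma 7 with $A=\mathbb F_p^*$. ∎

## 4. Proof of Theorem 1

Call $\sigma$ *good* if it has three distinct cycles $C_1,C_2,C_3$ with
$$s:=\sum_{j=1}^3\frac1{r(C_j)+1}<\frac23.$$
This forces $r(C_j)>0$ for each $j$.

**Proposition 9.** *If $\sigma$ is good, then $u$ takes every value modulo $p$ for all $p\in\mathcal P_\sigma$ outside a set of density zero.*

*Proof.* Choose $\varepsilon>0$ with $s+4\varepsilon<2/3$. Let $x$ be large, and put $N_j=\lceil x^{1/(r_j+1)}\rceil$.

Choose $m$ uniformly modulo $p-1$, and choose $g_j$ uniformly from $\{g\in B_j(N_j):Y_j(g)\ne0\}$, all independently. By Lemma 6(1), this set has $\gg N_j^{r_j}$ elements. Put $y_j=\overline{Y_j(g_j)}$.

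By Lemmas 5 and 6(2), all but $O(x^{1-\varepsilon})$ primes $p\in\mathcal P_\sigma\cap(x,2x]$ satisfy $|G_p|\ge x^{2/3-\varepsilon}$ and
$$L(y_j)\ll xN_j^{-r_j}+N_jx^\varepsilon\ll x^{1/(r_j+1)+\varepsilon}\qquad(j=1,2,3).$$
For these primes,
$$L(y_1)L(y_2)L(y_3)/|G_p|\ll x^{s+4\varepsilon-2/3}=o(1).$$
Lemma 8, with all $\chi_j=1$, shows that the right side of (3) takes each value in $\mathbb F_p$ with positive probability. Summing the exceptions over dyadic intervals completes the proof. ∎

For $d\ge16$, take $\sigma$ with cycles of lengths $4,5,7$ and with $d-16$ fixed points. The values of $r$ on these three cycles are $3,4,6$, and
$$\frac14+\frac15+\frac17=\frac{83}{140}<\frac23.$$
So $\sigma$ is good, which proves the first assertion of Theorem 1. The second follows from Proposition 9, Chebotarev's theorem and the next lemma.

**Lemma 10.** *The proportion of $\sigma\in S_d$ that are not good is $O((\log d)^2/d)$, with an absolute implied constant.*

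*Proof.* Choose $\sigma$ uniformly. The probability that it has at most two cycles is $\frac1d\big(1+\sum_{j<d}\frac1j\big)\ll(\log d)/d$. Otherwise, let $a\ge b\ge c$ be its three largest cycle lengths, and put $n=d-a-b-c$.

Let $\rho(n,c)$ be the probability that a random permutation of $n$ letters has no cycle longer than $c$, with $\rho(0,c)=1$. For $n\ge c$ we have $n\rho(n,c)=\sum_{j=1}^c\rho(n-j,c)$. By induction, $\rho(n,c)\le1/\lfloor n/c\rfloor!$. Also $d\le3a+n\le a(3+n/c)$. Hence a given triple $(a,b,c)$ occurs with probability at most
$$\frac{\rho(n,c)}{abc}\ll\frac{2^{-n/c}}{dbc}.\tag{4}$$
It occurs together with a further cycle of length $c$ with probability at most
$$\frac{\rho(n-c,c)}{abc^2}\ll\frac{2^{-n/c}}{dbc^2}.\tag{5}$$

We sum these bounds over $b,c\le d$ and $n\ge0$, which together determine $a$. The sum of $2^{-n/c}$ over all $n$ is $O(c)$. Over one residue class modulo $b$ or modulo $c$, it is $O(1)$. This gives the following bounds.

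- By (4), the event $c\le6$ has probability $\ll d^{-1}\sum_b1/b$.
- By (5), a further cycle of length $c$ has probability $\ll d^{-1}\sum_{b,c}1/(bc)$.
- By (4), the event $c\mid b$ has probability $\ll d^{-1}\sum_c\sum_{b:\,c\mid b}1/b$.
- For fixed $b$ and $c$, each of the events $b\mid a$ and $c\mid a$ puts $n$ in one residue class modulo $b$ or $c$. So each has probability $\ll d^{-1}\sum_{b,c}1/(bc)$.

All these bounds are $O((\log d)^2/d)$. If none of the events occurs, then each of $a,b,c$ is at least $7$ and is private to its own cycle. Since $\varphi(k)\ge4$ for $k\ge7$, we get $s\le3/5$, so $\sigma$ is good. ∎

## 5. Equidistribution

Proposition 9 uses only a small part of the period of $u$ modulo $p$. For Theorems 2 and 3 we must control the whole period.

Let $\delta_0=\delta(1/10)$ be the constant in Theorem BC. Fix three distinct primes $k_1,k_2,k_3\ge\max(5,1/\delta_0)$, and put $d_0=k_1+k_2+k_3$.

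From now on, $d\ge d_0$, and $\sigma$ has cycles $C_j$ of lengths $k_j$ together with $d-d_0$ fixed points. Thus
$$M=(X-1)\Phi_{k_1}\Phi_{k_2}\Phi_{k_3},\qquad r_j=k_j-1.$$
By (2), for $p\in\mathcal P_\sigma$ the integer $T_p=M(p)\le p^d$ is a period of $\bar u_n$.

**Lemma 11.** *Let $n_j$ be uniform modulo $T_p$, and let $y_j=\overline{Y_j(n_j)}$. Then $L(y_j)\ll x^{1/5+\varepsilon}$ for all but $O(x^{1-\varepsilon})$ primes $p\in\mathcal P_\sigma\cap(x,2x]$.*

*Proof.* Write $k=k_j$, $r=k-1$ and $q=p^k$. Fix $i\in C_j$, and let $H=\langle\bar\beta_i\rangle\subset\mathbb F_q^*$. Since $\beta_i^{[\Phi_k]}=\alpha_i^{[M]}=1$, the order of $H$ divides $\Phi_k(p)$. For $g\in\mathbb Z[X]$ we have
$$\overline{Y_j(g)}=\operatorname{Tr}_{\mathbb F_q/\mathbb F_p}\big(\bar\gamma_i\,\bar\beta_i^{\,g(p)}\big).$$
So $y_j$ is distributed as $\operatorname{Tr}(\bar\gamma_ih)$, with $h$ uniform in $H$.

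*Case 1: $|H|>p^{r/5}$.* Then $|H|>q^{4/25}$. Put $n=(q-1)/|H|$, so that $H$ is the group of $n$-th powers. Since $\gcd(p-1,\Phi_k(p))$ divides $k$, for large $p$ we have
$$\gcd\Big(n,\frac{q-1}{p-1}\Big)=\frac{\Phi_k(p)}{|H|}\gcd(p-1,|H|)\le\frac{2kq}{p|H|}<\frac{q^{9/10}}p.$$
As $k$ is prime, Theorem BC applies. For $t\ne0$ it gives
$$|\mathbb E\,\mathbf e(ty_j/p)|\ll q^{-\delta_0}+q^{-1}\ll1/p.$$
Hence $L(y_j)\ll1$.

*Case 2: $|H|\le p^{r/5}$.* Identify the domain $\mathcal O=\mathbb Z[X]/(\Phi_k)$ with the polynomials of degree less than $r$. The map $\pi(g)=\bar\beta_i^{\,g(p)}$ is a homomorphism from the additive group $\mathcal O$ onto $H$. Its kernel $\mathfrak a$ is an ideal, because $\pi(Xg)=\pi(g)^p$.

By the pigeonhole principle, $\mathfrak a$ contains some $\xi\ne0$ whose coefficients are at most $|H|^{1/r}\le p^{1/5}$ in absolute value. The elements $\xi,X\xi,\dots,X^{r-1}\xi$ of $\mathfrak a$ are linearly independent and have coefficients $O(x^{1/5})$. So every class modulo $\mathfrak a$ has a representative in $B_j(N)$, where $N\asymp x^{1/5}$ is an integer that does not depend on $p$.

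Choose one such representative for each class, and let $g$ be uniform among them. Let $g'$ be independent of $g$ and uniform in $B_j(N)$. Then $\pi(g+g')$ is uniform in $H$, so $\overline{Y_j(g+g')}$ has the same distribution as $y_j$.

Moreover, $g+g'$ lies in $B_j(2N)$ and takes each value with probability at most $N^{-r}$. Outside the exceptional set of Lemma 6(2) for $B_j(2N)$, we conclude that
$$L(y_j)\ll pN^{-2r}\big(N^r+N^{2r+1}x^{\varepsilon-1}\big)\ll x^{1/5+\varepsilon},$$
since $r\ge4$. ∎

For a periodic function $F$ on $\mathbb Z$, write $\mathbb EF$ for its mean. For $\theta\in\mathbb Q/\mathbb Z$, put $\widehat F(\theta)=\mathbb E_n[F(n)\mathbf e(-\theta n)]$. If $F$ has period $T$, then $\widehat F(\theta)=0$ unless $T\theta=0$. Set
$$\delta=\frac1{40},\qquad F_{p,v}(n)=1_{\bar u_n=v}-\frac1p.$$

**Proposition 12.** *There is a set $\mathcal P^*\subset\mathcal P_\sigma$, with the same density as $\mathcal P_\sigma$, such that*
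$$|\widehat{F_{p,v}}(\theta)|\le p^{-1-\delta}\qquad\text{for all }p\in\mathcal P^*,\ v\in\mathbb F_p,\ \theta\in\mathbb Q/\mathbb Z.$$

*Proof.* We may assume $T_p\theta=0$. The polynomials $Q_0,\dots,Q_3$ have no common root. So some $\mathbb Z[X]$-linear combination of them is a positive integer $R$.

Choose $n_0$ uniformly from $\{0,\dots,R-1\}$, and choose $m,n_1,n_2,n_3$ uniformly modulo $T_p$, all independently. The subgroup of $\mathbb Z/T_p\mathbb Z$ generated by $Q_0(p),\dots,Q_3(p)$ has index dividing $R$. Therefore
$$n=n_0+mQ_0(p)+\sum_{j=1}^3n_jQ_j(p)$$
is uniform modulo $T_p$.

Condition on $n_0$, and apply (3) to the shift of $u$ by $n_0$, which is again generic. The factor $\mathbf e(-\theta n)$ is a product of functions of modulus one of the separate variables $m,n_1,n_2,n_3$. So Lemma 8 applies. Using Lemma 5, and Lemma 11 for each of the $R$ shifts, we get
$$p\,|\widehat{F_{p,v}}(\theta)|\ll\big(x^{3/5+3\varepsilon}/x^{2/3-\varepsilon}\big)^{1/2}=x^{-1/30+2\varepsilon}.$$
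This holds for all $v$ and $\theta$, for all but $O(x^{1-\varepsilon})$ primes $p\in\mathcal P_\sigma\cap(x,2x]$. With $\varepsilon=1/300$, the exponent is $-2/75<-1/40$. ∎

Theorem 2 is the case $\theta=0$.

## 6. Proof of Theorem 3

The events $p\mid u_n$ for different $p$ need not be independent, because the periods $T_p$ share factors. We first select primes for which these common factors are not too large.

Put $\kappa=k_1k_2k_3$. Since $M$ divides $X^\kappa-1$ and $\kappa$ is odd,
$$M\text{ has at most }\kappa^{\omega(g)}\text{ roots modulo any integer }g\ge1.\tag{6}$$

**Lemma 13.** *There is $s_0=s_0(d)>0$ such that, for every large $x$, there is a set $\mathcal B\subset\mathcal P^*\cap(x,x^2]$ with*
$$s_0\le\sum_{p\in\mathcal B}\frac1p\le1,\qquad \gcd(T_p,T_{p'})\le(p')^{1+\delta}\quad\text{for all }p<p'\text{ in }\mathcal B.$$

*Proof.* Let $0<\eta<1/4$. Let $S_p$ be the largest divisor of $M(p)$ composed of primes at most $p^\eta$. With $\ell$ running over primes,
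$$\sum_{y<p\le2y}\log S_p\le\sum_{\ell\le(2y)^\eta}\ \sum_{\substack{\nu\ge1\\ \ell^\nu\le(2y)^d}}(\log\ell)\,\#\{p\in(y,2y]:\ell^\nu\mid M(p)\}.$$
If $\ell^\nu\le y^{1/2}$, then (6) and the Brun–Titchmarsh inequality bound the count by $O_d(y/(\ell^\nu\log y))$. Otherwise (6) bounds it by $O_d(y^{1/2})$. For large $y$, the sum is therefore
$$\ll_d\eta y+y^{1/2+\eta}\log y\ll_d\eta y.$$
Hence only $O_d(\eta y/\log y)$ primes in $(y,2y]$ have $S_p>p^\delta$.

The density of $\mathcal P^*$ is at least $1/d!$. Fix $\eta$ sufficiently small in terms of $d$. Then for large $x$, the set
$$\mathcal V=\{p\in\mathcal P^*\cap(x,x^2]:S_p\le p^\delta\}$$
satisfies $\sum_{p\in\mathcal V}1/p\gg_d1$.

Join $p<p'$ in $\mathcal V$ by an edge if $\gcd(T_p,T_{p'})>(p')^{1+\delta}$. In that case $g=\gcd(T_p,T_{p'}/S_{p'})$ exceeds $p'$, so $p$ is a root of $M$ modulo $g$ that lies in $[0,g)$.

The integer $T_{p'}/S_{p'}$ has at most $d/\eta$ prime factors, counted with multiplicity. Given $p'$, there are thus at most $2^{d/\eta}$ choices for $g$. By (6), each gives at most $\kappa^{d/\eta}$ choices for $p$. So every vertex has $O_d(1)$ smaller neighbours.

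Colouring the vertices greedily in increasing order splits $\mathcal V$ into $O_d(1)$ sets that contain no edges. Take for $\mathcal B$ the one with the largest sum of reciprocals. The upper bound holds because $\sum_{x<p\le x^2}1/p\to\log2$. ∎

For such a set $\mathcal B$, define
$$Z(n)=\#\{p\in\mathcal B:p\mid u_n\},\qquad W=1-\frac Z2+\frac{Z(Z-1)}4.$$
For $Z=0,1,2$, the values of $W$ are $1,\frac12,\frac12$. For $Z\ge3$ we have $W\ge1$. Thus $W\ge2^{-Z}$. Put $\lambda=1-s_0/4$.

**Lemma 14.** *There is a constant $\mu\in[0,\lambda]$ such that every Fourier coefficient of $W-\mu$ is $O(x^{-\delta/2})$.*

*Proof.* Write $F_p=F_{p,0}$ and $s=\sum_{p\in\mathcal B}1/p$. With sums over $\mathcal B$,
$$W=1-\frac12\sum_p\Big(\frac1p+F_p\Big)+\frac12\sum_{p<p'}\Big(\frac1p+F_p\Big)\Big(\frac1{p'}+F_{p'}\Big).$$
Let $\mu$ be the value obtained by replacing every $F_p$ by $0$. Then
$$0\le\mu\le1-s/2+s^2/4\le\lambda.$$

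By Proposition 12, the terms linear in the $F_p$ contribute $\ll\sum_{p>x}p^{-1-\delta}\ll x^{-\delta}$ to each Fourier coefficient.

For the products, note that a given $\theta$ has at most $\gcd(T_p,T_{p'})$ representations as $\theta_1+\theta_2$ with $T_p\theta_1=T_{p'}\theta_2=0$. Hence the products contribute at most
$$\sum_{p\in\mathcal B}p^{-1-\delta}\sum_{\substack{p'\in\mathcal B\\ p'>p}}\frac{\gcd(T_p,T_{p'})}{(p')^{1+\delta}}.\tag{7}$$

Fix $p$ and a divisor $g$ of $T_p$. By (6), the primes $p'$ in the inner sum with $\gcd(T_p,T_{p'})=g$ lie in at most $\kappa^{\omega(g)}$ classes modulo $g$. In each class, the least such $p'$ contributes at most $1$, by Lemma 13. The others contribute at most $\sum_{i\ge1}g(ig)^{-1-\delta}\ll1$.

By the divisor bound and $T_p\le p^d$, the inner sum is therefore $\ll\sum_{g\mid T_p}\kappa^{\omega(g)}\ll p^{\delta/2}$. So (7) is $O(x^{-\delta/2})$. ∎

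*Proof of Theorem 3.* Choose an integer $b=b(d)\ge2$ with $(4d+4)/(b-1)\le\delta/4$. Fix a large $x_1$, and put $x_{j+1}=x_j^b$. Lemma 13 gives disjoint sets $\mathcal B_j\subset(x_j,x_j^2]$, with associated functions $W_j$. Put
$$V_J=\prod_{j\le J}W_j,\qquad D_J=\prod_{j\le J}x_j^{4d+4}.$$
Then $V_J(n)\ge2^{-\omega(u_n)}$ for $n\ge0$, and $D_J\le x_{J+1}^{\delta/4}$.

Each $W_j$ is a sum of at most $x_j^4$ functions, each bounded by $1$ in absolute value and of period at most $x_j^{4d}$. Expanding the product gives
$$\sum_\theta|\widehat{V_J}(\theta)|\le D_J,\qquad\sum_{n\le x}V_J(n)=x\,\mathbb EV_J+O(D_J).\tag{8}$$

Since $V_J\ge0$, Lemma 14 and the first bound in (8) yield
$$\mathbb EV_{J+1}\le\lambda\,\mathbb EV_J+O\big(x_{J+1}^{-\delta/2}D_J\big)\le\lambda\,\mathbb EV_J+O\big(x_{J+1}^{-\delta/4}\big).$$
The $x_j$ grow doubly exponentially, so $\sum_j\lambda^{-j}x_j^{-\delta/4}$ converges. It follows that $\mathbb EV_J\ll\lambda^J$.

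Given a large $x$, take the largest $J$ with $x_{J+1}\le x$. Then $J=\log\log x/\log b+O(1)$. The second formula in (8) gives
$$\sum_{n\le x}2^{-\omega(u_n)}\ll x\lambda^J+x^{\delta/4}\ll\frac{x}{(\log x)^c},\qquad c=\frac{\log(1/\lambda)}{\log b}>0.$$

The bound for prime terms follows at once. The number of $n\le x$ with $\omega(u_n)\le c\log\log x$ is $\ll x(\log x)^{-c(1-\log2)}=o(x)$. Finally, $u_n=0$ for only finitely many $n$, by Lemma 4 and the Skolem–Mahler–Lech theorem. ∎

## References

[Ba] C. Ballot, *Density of prime divisors of linear recurrences*, Mem. Amer. Math. Soc. 115 (1995), no. 551.

[BBG] J. Bajpai, S. Bhakta and V. C. García, *Exponential sums in prime fields for modular forms*, arXiv:2007.15482.

[BC] J. Bourgain and M.-C. Chang, *A Gauss sum estimate in arbitrary finite fields*, C. R. Math. Acad. Sci. Paris 342 (2006), 643–646.

[BKT] J. Bourgain, N. Katz and T. Tao, *A sum-product estimate in finite fields, and applications*, Geom. Funct. Anal. 14 (2004), 27–57.

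[ESS] J.-H. Evertse, H. P. Schlickewei and W. M. Schmidt, *Linear equations in variables which lie in a multiplicative group*, Ann. of Math. 155 (2002), 807–836.

[FH] K. Ford and H. Halberstam, *The Brun–Hooley sieve*, J. Number Theory 81 (2000), 335–350.

[GM] R. Gupta and M. R. Murty, *A remark on Artin's conjecture*, Invent. Math. 78 (1984), 127–130.

[Ho] C. Hooley, *Applications of Sieve Methods to the Theory of Numbers*, Cambridge University Press, 1976.

[Jä] O. Järviniemi, *Positive lower density for prime divisors of generic linear recurrences*, Math. Proc. Cambridge Philos. Soc. (2023), doi:10.1017/S0305004123000257; arXiv:2102.04042.

[JT] O. Järviniemi and J. Teräväinen, *Composite values of shifted exponentials*, arXiv:2010.01789.

[Ma] C. R. Matthews, *Counting points modulo $p$ for some finitely generated subgroups of algebraic groups*, Bull. London Math. Soc. 14 (1982), 149–154.

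[MS] P. Moree and P. Stevenhagen, *A two-variable Artin conjecture*, J. Number Theory 85 (2000), 291–304.

[MSS] M. R. Murty, F. Séguin and C. L. Stewart, *A lower bound for the two-variable Artin conjecture and prime divisors of recurrence sequences*, J. Number Theory 194 (2019), 8–29.

[OA] OpenAI, *Primitive roots for every admissible integer base*, preprint, October 2026, github.com/openai/math.

[Os] H. Osada, *The Galois groups of the polynomials $X^n+aX^l+b$*, J. Number Theory 25 (1987), 230–238.

[Po] G. Pólya, *Arithmetische Eigenschaften der Reihenentwicklungen rationaler Funktionen*, J. Reine Angew. Math. 151 (1921), 1–31.

[Ro] H. Roskam, *Prime divisors of linear recurrences and Artin's primitive root conjecture for number fields*, J. Théor. Nombres Bordeaux 13 (2001), 303–314.

[Sh] I. E. Shparlinski, *The number of different prime divisors of recurrence sequences*, Mat. Zametki 42 (1987), 494–507.

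[St] P. J. Stephens, *Prime divisors of second-order linear recurrences I*, J. Number Theory 8 (1976), 313–332.
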